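\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbf{d}}
\newcommand{\MI}{\mathbf{I}}
\newcommand{\dcl}{\operatorname{dcl}}

\title{Planar van der Corput and Sharp Sublevel Exponents for Almost All Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider sublevel sets of a function on the unit square whose mixed derivative of order $(j,k)$ is at least one, with no other hypothesis. The problem of Carbery, Christ and Wright is to decide whether the best uniform exponent is $1/(j+k)$. We prove that it is for a set of orders of density one, namely whenever $|j-k|\ge C(j+k)^{13/14}$. For all remaining orders, including $j=k$, we prove this asymptotically.
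\end{abstract}

\section{Introduction}

This paper concerns the sublevel sets
\begin{equation}\label{eq:set}
E_\epsilon(u)=\{(x,y)\in[0,1]^2:|u(x,y)|\le\epsilon\},\qquad \partial_1^j\partial_2^ku\ge1,
\end{equation}
where $j,k\ge1$ and $u\in C^{j+k}([0,1]^2)$ is real valued. Carbery-Christ-Wright \cite{CCW} showed that
\begin{equation}\label{eq:est}
|E_\epsilon(u)|\le C\epsilon^{1/N}
\end{equation}
for some $N$ and $C$ independent of $u$ and $\epsilon$. Let $N(j,k)$ be the infimum of the admissible $N$. Their work left open the following question (see also \cite{CW,CSZ}): Is $N(j,k)=j+k$, as the one-dimensional van der Corput lemma suggests?

For $j\ge k$, the bound of \cite{CCW} is $N(j,k)\le k(j+1)$, which answers the question when $k=1$. The exponent $1/(j+k)$ is also obtained in \cite{CCW} for polynomials of bounded degree, and under a sign condition on a higher pure derivative. Recently Chen-Silier-Zhang \cite{CSZ} settled the orders $(2,2)$, $(2,3)$ and $(3,3)$, with logarithmic losses. They point out that their argument does not extend directly to $(4,4)$. For large comparable orders, the bound in the literature is quadratic while the expected value is linear.

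\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $j,k\ge1$,
\begin{equation*}
j+k\le N(j,k)\le\max\Big\{j+k,\ 2\sqrt{jk}+C(j+k)^{6/7}\Big\}.
\end{equation*}
\end{theorem}

Since $j+k-2\sqrt{jk}\ge(j-k)^2/(2(j+k))$, the first entry of the maximum is usually the larger one.

\begin{corollary}\label{cor:main}
There is an absolute constant $C$ such that
\begin{itemize}
\item[(i)] (Off the diagonal) $N(j,k)=j+k$ whenever $|j-k|\ge C(j+k)^{13/14}$, and so for all but $O(n^{27/14})$ of the pairs $j,k\le n$;
\item[(ii)] (All orders) $0\le N(j,k)-(j+k)\le C(j+k)^{6/7}$.
\end{itemize}
\end{corollary}

In particular, $N(k,k)\le k(k+1)$ improves to $N(k,k)=2k+O(k^{6/7})$. This falls short of a complete answer, since inside the thin band excluded in (i) we determine $N(j,k)$ only asymptotically. We also make no claim about the endpoint $N=j+k$ in \eqref{eq:est}.

As in \cite{CCW,CSZ}, positivity enters through divided differences. We do not, however, look for a Cartesian grid inside $E_\epsilon(u)$. Instead we differentiate the inequality $|u|\le\epsilon$ along the sublevel set, modulo the kernel of $\partial_1^j\partial_2^k$. Each derivative loses some precision, and we bound the total loss by the information that the two coordinates of a typical point carry about each other.

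In Section \ref{sec:back} we make the notion of a typical point precise, rescale, and prove a projection estimate. Section \ref{sec:one} treats the loss from one derivative. That estimate involves rounding to an integer, which is wasteful at high orders, and Section \ref{sec:many} removes the rounding by taking many derivatives at once. In Section \ref{sec:opt} we choose the order of differentiation and add up the losses.

\subsection{Notation and conventions}
\begin{itemize}
\item We write $\mu=\partial_1^j\partial_2^ku$, and $\mu(R)$ for its integral over a rectangle $R$.
\item The letters $X,Y,S$ denote variables, while $(x,y)$ will be a fixed point.
\item Precisions, dimensions and the auxiliary small parameters are ordinary real numbers.
\item Every statement in Sections \ref{sec:back}--\ref{sec:many} has a counterpart with the coordinates interchanged, which we use without comment.
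\end{itemize}

\section{Background}\label{sec:back}

\subsection{Valuations and dimension}

To avoid repeated pigeonholing we use Hrushovski's coarse dimension \cite[Section 2]{Hr}. A self-contained account is in \cite[Section 2.1]{BB}.

Fix $j,k$ and a number $N>0$ for which \eqref{eq:est} fails with every constant. Then there are $\delta_n\to0$ and functions $u_n$ as in \eqref{eq:set} with $|E_{\delta_n^N}(u_n)|\ge\delta_n$. Put $L=j+k+3$. By averaging, some translate of the lattice $\lceil\delta_n^{-L}\rceil^{-1}\Z^2$ has at least $\delta_n^{1-2L}$ points in this set. Consider the structure $(\R,+,\cdot,<,\Z,\exp,u_n,\delta_n)$, together with this lattice and a constant for each real number. Expand it to have Skolem functions and a counting function for every definable family. We work in a sufficiently saturated and homogeneous elementary extension of a nonprincipal ultraproduct of these structures. Thus $\delta$ is a positive infinitesimal, and the theorems of calculus apply to definable functions.

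Let $v(a)\in[-\infty,\infty]$ be the standard part of $\log|a|/\log\delta$. This is a valuation. For a vector or a polynomial we take the minimum over coefficients, and we call $a$ \emph{moderate} if $v(a)>-\infty$. For a tuple $a$ and a parameter set $F$, put
\begin{equation*}
\D(a\mid F)=\inf\{-v(\#Z): a\in Z,\ Z\text{ definable over }F\}.
\end{equation*}
This depends only on the type of $(a,F)$ and decreases as $F$ grows. We use two standard facts.
\begin{itemize}
\item[(D1)] $\D(a,b\mid F)=\D(a\mid F)+\D(b\mid F,a)$.
\item[(D2)] If $F\subset F'$, some conjugate $a'$ of $a$ over $F$ is \emph{independent} of $F'$ over $F$, meaning that $\D(a'\mid F')=\D(a\mid F)$.
\end{itemize}
Here conjugates are tuples of the same type. All dimensions below are finite. By (D1) they obey the usual rules for Shannon entropy, with $\MI(a;b\mid F)=\D(a\mid F)-\D(a\mid F,b)$ as mutual information. We write $\dcl(F)$ for the set of elements definable over $F$.

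We say that $F$ \emph{determines} $a$ if $\D(a\mid F)=0$. Let $[a]_\sigma=\delta^\sigma\lfloor a/\delta^\sigma\rfloor$, taken coefficientwise. We say that $F$ determines $a$ \emph{to precision} $\sigma$ if it determines $[a]_\sigma$. If $v(a-b)\ge\sigma$, then $b$ determines $a$ to precision $\sigma$. For a scalar $|z|\le1$, the function $p\mapsto\D([z]_p\mid F)$ is nondecreasing, $1$-Lipschitz and zero at $p=0$. We call $z$ \emph{spread over} $F$ if this function is positive for every $p>0$.

\subsection{Reduction to a spread point}

The following rescaling is a form of the two-ends reduction. Choose a lattice point $(x,y)$ with $|u(x,y)|\le\delta^N$ and $\D(x,y)\ge2L-1$, which is possible by saturation. Then $\D(x\mid y)\ge L-1$. Let $p_0$ be the largest $p$ such that $y$ determines $[x]_p$, and define $q_0$ symmetrically. Since $\D(x\mid[x]_p)\le\max\{L-p,0\}$, we have $0\le p_0,q_0\le1$.

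Name $[x]_{p_0}$ and $[y]_{q_0}$ by constants, and replace $x$, $y$ and $u$ by
\begin{equation*}
\frac{x-[x]_{p_0}}{\delta^{p_0}},\qquad\frac{y-[y]_{q_0}}{\delta^{q_0}},\qquad
\delta^{-jp_0-kq_0}u\big([x]_{p_0}+\delta^{p_0}X,[y]_{q_0}+\delta^{q_0}Y\big).
\end{equation*}
We still have $\mu\ge1$ on a definable rectangle. Now $x$ is spread over $y$, and $y$ is spread over $x$. In particular, the distance from $(x,y)$ to the boundary exceeds $\delta^p$ for every $p>0$. Put
\begin{equation*}
e=N-jp_0-kq_0,\quad A=L-p_0-\D(x),\quad B=L-q_0-\D(y),\quad I=\MI(x;y).
\end{equation*}
Then $v(u(x,y))\ge e$, the numbers $A,B,I$ are nonnegative, and
\begin{equation}\label{eq:budget}
p_0+A+I\le1,\qquad q_0+B+I\le1.
\end{equation}
Counting lattice points gives $\D([x]_p)\ge\min\{p,L-p_0\}-A$, so
\begin{equation}\label{eq:depth}
p\le A+\D([x]_p)\qquad\text{whenever }\D([x]_p)\le k+1.
\end{equation}
Our goal is the following.

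\begin{proposition}\label{prop:goal}
We have $e\le jA+kB+\Lambda I$, where $\Lambda$ is the maximum in Theorem \ref{thm:main}.
\end{proposition}

We need many typical points on the vertical line through $x$. Because of the Skolem functions, $\dcl(x)$ is an elementary substructure. Let $(y_i)_{i\in\Q}$, with $y_1=y$, be a Morley sequence of a coheir of the type of $y$ over $\dcl(x)$ (see \cite[Section 2.2]{Si}). This means the following for us. The sequence is indiscernible over $x$, and
\begin{itemize}
\item[(C)] a formula over $x$ satisfied by some of the $y_i$ remains true when all those of index above a given threshold are replaced by suitable elements of $\dcl(x)$.
\end{itemize}
Applying (C) to cardinality bounds shows that each $y_i$ is independent of the later ones over $x$. Hence the $y_i$ are jointly independent over $x$. Since $y$ is spread, $v(y_i-y_l)=0$ for $i\ne l$. After reflecting the variables, and changing the sign of $u$ if needed, we may assume that this sequence and its counterpart for $x$ are increasing.

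\subsection{Intuition: Where $2\sqrt{jk}$ comes from}

This subsection is heuristic and is not used in the proofs. Suppose we know that $u$ vanishes to order $r$ in the second variable, modulo the kernel. Then about $k/r$ horizontal lines suffice to form a $k$th divided difference. Their common section should have measure $\delta^{k/r}$, so a derivative in the first variable should lose $k/r$ in precision. These losses draw on a common budget. If we differentiate along the segment from $(0,0)$ to $(a,b)$, they should total $ka/b$ in one direction and $jb/a$ in the other. The least possible sum is $2\sqrt{jk}$. The main difficulty is to make sense of $k/r$ lines when $k/r$ is not an integer.

\subsection{Sharpness of Theorem \ref{thm:main}}

The function $u=(X+Y-1)^{j+k}/(j+k)!$ has $\mu=1$ and $|E_\epsilon(u)|\approx\epsilon^{1/(j+k)}$. Hence $N(j,k)\ge j+k$.

\subsection{A projection estimate}

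The next lemma is a subcritical projection theorem of the kind studied in \cite{BH,Lin}. The Wronskian argument is that of Guruswami-Kopparty \cite{GK}, whose subspace designs were combined with entropic Brascamp-Lieb inequalities in \cite{BCDZ}. We prove the form that we need.

\begin{lemma}\label{lem:proj}
Let $1\le r\le n$, let $g$ be a tuple of polynomials of degree less than $n$, and let $z$ be spread over $(F,g)$. Put $\pi g=(g(z),\dots,g^{(r-1)}(z))$. If $F$ determines $g$ to some precision $\sigma'\le\sigma$, then
\begin{equation*}
\D([g]_\sigma\mid F,z,[\pi g]_\sigma)\le(1-r/n)\,\D([g]_\sigma\mid F).
\end{equation*}
\end{lemma}

\begin{proof}
Take independent conjugates $z_1,\dots,z_T$ of $z$ over $(F,g)$. Let $d>0$ divide $\sigma-\sigma'$, and put $\bar z_i=[z_i]_d$ and $\Bbbk=\Q(\bar z_1,\dots,\bar z_T)$. Every nonzero integer polynomial in $\bar z_1,\dots,\bar z_i$ has valuation zero. Indeed, by induction its leading coefficient in $\bar z_i$ does, and a positive valuation would put $z_i$ within $\delta^p$ of a root for some $p>0$. This is impossible because $z_i$ is spread over the earlier points. So $v=0$ on $\Bbbk\setminus\{0\}$.

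Fix $\tau\in\{\sigma',\sigma'+d,\dots,\sigma-d\}$ and put $h=\delta^{-\tau}(g-[g]_\tau)$. Let $V$ be the dual of the space of polynomials over $\Bbbk$ of degree less than $n$. For a subspace $U\subset V$ with basis $(\lambda_l)$, set
\begin{equation*}
\phi(U)=\D\big(([\lambda_l(h)]_d)_l\mid F,\bar z,[g]_\tau\big).
\end{equation*}
This does not depend on the basis, and $\phi$ is monotone and submodular. Let $U_i$ be spanned by the derivatives of order less than $r$ at $\bar z_i$. We claim that
\begin{equation}\label{eq:avg}
\frac1T\sum_i\phi(U_i)\ge\Big(\frac rn-\frac{n^3}T\Big)\phi(V).
\end{equation}

Given $\eta>0$, build a flag $0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_q=V$ as follows. Let $\kappa_l$ be the infimum of $(\phi(U)-\phi(V_{l-1}))/\dim(U/V_{l-1})$ over $U\supsetneq V_{l-1}$, and let $V_l$ attain it to within $\eta$. Then $\kappa_{l+1}\ge\kappa_l-n\eta$. By submodularity,
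\begin{equation*}
\phi(U_i)\ge\sum_l\big(\phi(V_{l-1}+U_i\cap V_l)-\phi(V_{l-1})\big)\ge\sum_l\kappa_l\dim\frac{U_i\cap V_l}{U_i\cap V_{l-1}}.
\end{equation*}
For all but $n^3$ indices $i$, the Wronskians of the polynomial spaces $V_l^\perp$ are nonzero at $\bar z_i$. For such $i$,
\begin{equation*}
\dim(U_i\cap V_l)=\max\{0,r+\dim V_l-n\}\le\frac rn\dim V_l,
\end{equation*}
with equality when $l=q$. Summation by parts gives $\phi(U_i)\ge\frac rn\phi(V)-O_n(\eta)$. Letting $\eta\to0$ proves \eqref{eq:avg}.

Let $\pi_i$ be the jet map at $z_i$. Together with $[g]_\tau$, the data $z_i,[\pi_ig]_\sigma$ determine the $U_i$-components of $h$ to precision $d$. Therefore
\begin{equation*}
\D([g]_{\tau+d}\mid F,\bar z,[g]_\tau,z_i,[\pi_ig]_\sigma)\le\phi(V)-\phi(U_i).
\end{equation*}
Sum over $\tau$, average over $i$, and use $\D(\bar z)\le Td$. The left side of the lemma is then at most $(1-r/n+n^3/T)\D([g]_\sigma\mid F)+Td$. Let $d\to0$ and then $T\to\infty$.
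\end{proof}

\section{Local Estimates for One Derivative}\label{sec:one}

Let $0\le a<j$, $0\le b<k$ and $\sigma\in\R$. We call $(a,b,\sigma)$ \emph{attainable} if
\begin{equation*}
v\big(\partial_1^c\partial_2^du(x,y)-H_c^{(d)}(y)-G_d^{(c)}(x)\big)\ge\sigma\qquad(c\le a,\ d\le b)
\end{equation*}
for some polynomials $H_c(Y)$ of degree less than $k$ over $\dcl(x)$ and $G_d(X)$ of degree less than $j$ over $\dcl(y)$, with $H_0=G_0=0$. If $a=j$ or $b=k$, we declare $(a,b,\sigma)$ attainable exactly when $\sigma\le0$. The triple $(0,0,e)$ is attainable. We will bound $e$ by moving from there to $a=j$ or $b=k$.

Fix an attainable triple with $a<j$ and $b<k$, and put
\begin{equation*}
J=j-a,\qquad r=b+1,\qquad t=\lceil k/r\rceil+1.
\end{equation*}
For a function of $Y$, let $\pi_i$ denote the vector of its derivatives of order less than $r$ at $y_i$. Let $G_{d,i}$ be defined from $y_i$ as $G_d$ is from $y$, and set
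\begin{equation*}
w_i(X)=\pi_i\partial_1^au(X,\cdot)-\big(G_{d,i}^{(a)}(X)\big)_{d<r}.
\end{equation*}
The function $w_i$ is definable from $y_i$ alone. Put $e_0=\sigma$, $e_J=0$ and
\begin{equation*}
e_c=\sup_Hv\big(w_1^{(c)}(x)-\pi_1H\big)\qquad(0<c<J),
\end{equation*}
where $H$ runs over polynomials of degree less than $k$ over $\dcl(x)$. Directly from the definitions,
\begin{equation}\label{eq:attain}
(a+n,b,\sigma')\text{ is attainable if }n\le J\text{ and }\sigma'<\min_{c\le n}e_c.
\end{equation}
For $p>0$, write
\begin{equation*}
\Omega_p=[x-\delta^p,x+\delta^p],\qquad\rho(p)=v\big(\mu(\Omega_p\times[y_1,y_2])\big),
\end{equation*}
and let $2\Omega_p$ be the concentric interval of twice the length. The function $\rho$ is nondecreasing, satisfies $\rho(p)\le p$, and may take the value $-\infty$. By indiscernibility, any two of the $y_i$ give the same $\rho$.

List the nodes $y_1,y_2,\dots,y_t$, each repeated $r$ times. A \emph{window} $\lambda$ is a string of $k+1$ consecutive entries starting at a copy of $y_1$. Let $f_\lambda(X)$ be the $k$th divided difference on $\lambda$ of the Hermite data $w_i(X)$. It is a linear combination of the components of the $w_i(X)$, and it annihilates polynomials in $Y$ of degree less than $k$. Its coefficients are rational in the nodes, with products of differences $y_i-y_l$ as denominators. Since the $G_{d,i}$ have degree less than $j$,
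\begin{equation}\label{eq:spline}
f_\lambda^{(J)}(X)=\int B_\lambda(Y)\mu(X,Y)\,dY>0,
\end{equation}
where $B_\lambda\ge0$ is the B-spline of mass $1/k!$ with these nodes \cite{dB}. It is a marginal of Lebesgue measure on a simplex, so on its support $B_\lambda^{1/(k-1)}$ is concave (and $B_\lambda$ is constant if $k=1$). The support contains $[y_1,y_2]$. Hence $v(B_\lambda)\le0$ on $[y_{4/3},y_{5/3}]$.

\begin{lemma}\label{lem:basic}
The following hold.
\begin{itemize}
\item[(i)] $v(f_\lambda(x))\ge\sigma$, and $e_c=\min_\lambda v(f_\lambda^{(c)}(x))$ for $0<c<J$.
\item[(ii)] Let $c<J$ and $p>0$, and suppose that $v(f^{(c)}_\lambda)\ge\tau$ on $2\Omega_p$ for every $\lambda$. Then $\rho(p)+(J-1-c)p\ge\tau$, and $e_l+(l-c)p\ge\tau$ for $c<l\le J$.
\item[(iii)] Let $g$ be an $F$-definable function on an interval containing $2\Omega_p$, with $g^{(n)}>0$ for some $n\ge1$. If $v(g(x))\ge\tau$ and $F$ does not determine $[x]_p$, then $v(g)\ge\tau$ on $2\Omega_p$.
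\end{itemize}
\end{lemma}

\begin{proof}
(i) A polynomial over $\dcl(x)$ fits the data equally well at every $y_i$. This gives the lower bounds on $v(f_\lambda^{(c)}(x))$. Conversely, let $H$ interpolate the data $w_i^{(c)}(x)$ at the $k$ entries after the last copy of $y_1$. Take the windows from right to left. Each introduces one more derivative at $y_1$, with a coefficient of valuation zero. Thus $v(w_1^{(c)}(x)-\pi_1H)\ge\min_\lambda v(f_\lambda^{(c)}(x))$. Since $H$ is definable from $x,y_2,\dots,y_t$, property (C) replaces it by a polynomial over $\dcl(x)$ with arbitrarily small loss.

(ii) Suppose $|g|\le1$ and $g^{(n)}\ge0$ on $[-2,2]$. Integrating by parts against a bump function bounds $\int_{-1}^1g^{(n)}$. Taylor's formula then bounds the derivatives of order less than $n$ at $0$. Apply this to a rescaling of $f_\lambda^{(c)}$, and use (i) and \eqref{eq:spline}. The case $l=J$ follows from $\rho(p)\le p$.

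(iii) For $\tau'<\tau$, the equation $|g|=\delta^{\tau'}$ has at most $2n$ solutions. If one of them were in $2\Omega_p$, then $F$ would determine $[x]_p$. So $|g|<\delta^{\tau'}$ on $2\Omega_p$.
\end{proof}

For $1\le s\le k+1$, let $P(s)$ be the largest $p$ such that $y_1,\dots,y_s$ determine $[x]_p$. Put $P(s)=P(k+1)$ for larger $s$. Independence gives $\MI(x;y_1,\dots,y_s)\le sI$. By \eqref{eq:depth}, $P(s)$ is finite and
\begin{equation}\label{eq:crude}
P(s)\le A+\D([x]_{P(s)})\le A+sI.
\end{equation}

\begin{corollary}\label{cor:step}
We have $e_c\ge\sigma-cP(t)$ for $c\le J$, and $\rho(p)+(J-1)p\ge\sigma$ for $p>P(t)$. In particular, $(a+1,b,\sigma')$ is attainable for every $\sigma'<\sigma-P(t)$.
\end{corollary}

\begin{proof}
For $p>P(t)$, apply Lemma \ref{lem:basic}(iii) to each $f_\lambda$ with $F=\{y_1,\dots,y_t\}$. Then apply (ii) with $c=0$.
\end{proof}

Iterating in both variables, we see that
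\begin{equation}\label{eq:full}
(j-1,k-1,\tilde\sigma)\text{ is attainable for some }\tilde\sigma\in\R.
\end{equation}
The bounds \eqref{eq:crude} cannot all be sharp at once.

\begin{lemma}\label{lem:amort}
For every finite $F\subset\dcl(x)$,
\begin{equation*}
\sum_{s\ge1}\frac{\D([x]_{P(s)}\mid F)}{s(s+1)}\le\MI(x;y\mid F).
\end{equation*}
\end{lemma}

\begin{proof}
Put $c_s=\MI(x;y_1,\dots,y_s\mid F)$ and $z=[x]_{P(s)}$. The numbers
\begin{equation*}
\MI(x;y_i\mid F,z,y_1,\dots,y_{i-1})=\D(y_i\mid F,z,y_1,\dots,y_{i-1})-\D(y\mid x)
\end{equation*}
are nonincreasing in $i$, by indiscernibility. The first $s$ of them add up to $c_s-\D(z\mid F)$, and the next equals $c_{s+1}-c_s$. Hence $c_s/s-c_{s+1}/(s+1)\ge\D(z\mid F)/(s(s+1))$. Now sum over $s$.
\end{proof}

\section{Local Estimates for Many Derivatives}\label{sec:many}

Let $p_1=\inf\{p>0:\rho(p)>-\infty\}$. This number does not depend on the triple $(a,b,\sigma)$, and $p_1\le P(t)$ by Corollary \ref{cor:step}. The next theorem replaces the integer $t$ by almost exactly $k/r$.

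\begin{theorem}\label{thm:run}
Let $(a,b,\sigma)$ be attainable with $r=b+1<k$, and let $4\le M<n\le j-a$ be integers. There is a number $P^*\le P(t)$ with the following properties.
\begin{itemize}
\item[(i)] $(a+n,b,\sigma')$ is attainable for every $\sigma'<\sigma-(n-M)P^*-MP(t)$.
\item[(ii)] Let $\zeta>0$, and let $F\subset\dcl(x)$ be finite and contain $[x]_{p_1}$. Then there is a finite $F'\subset\dcl(x)$ containing $F$ and $[x]_{P^*}$ such that
\begin{equation*}
\Big(\frac rk-\frac{16t}M\Big)\D(F'\mid F)\le\MI(F';y\mid F)+\zeta.
\end{equation*}
\end{itemize}
\end{theorem}

\subsection{The Range of Very Large Mass}

Since $\mu$ has no upper bound, $p_1$ may be positive. We first show that $y$ nearly determines $[x]_{p_1}$.

\begin{lemma}\label{lem:stair}
If $n\ge1$ and $2n\le\min\{j,k\}$, then $\D([x]_{p_1}\mid y)\le I/n$.
\end{lemma}

\begin{proof}
Suppose instead that $n\D([x]_p\mid y)>I$ for some $0<p<p_1$. Using (D2), choose $\beta_0,\alpha_1,\beta_1,\dots,\alpha_n,\beta_n$ in this order, each independent of the earlier points over its immediate predecessor. We can do this so that $(\alpha_i,\beta_{i-1},\beta_i)$ is conjugate to $(x,y_1,y_2)$ and $\alpha_i<\alpha_{i+1}$. Call the increasing function $\gamma$ that equals $\alpha_i$ on $(\beta_{i-1},\beta_i)$ a \emph{staircase}.

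The tuple $([\alpha_i]_p)_i$ has dimension at least $n\D([x]_p\mid y)$ over $\beta_0$. Adding $\beta_n$ lowers this by at most $I$. So for small $\zeta>0$, some $[\alpha_i]_p$ is not determined by $\beta_0$, $\beta_n$ and all the $[\beta_l]_\zeta$. Take three independent conjugate staircases over these parameters. Their values of $\alpha_i$ are more than $\delta^p$ apart. Let $\gamma$ be the one with the middle value, and let $\gamma',\gamma''$ be the other two.

Let $T(\alpha,\beta)$ be the Taylor polynomial of $u$ at $(\alpha,\beta)$ of bidegree $(j-1,k-1)$. It satisfies
\begin{equation*}
\partial_\alpha\partial_\beta T=\mu(\alpha,\beta)\frac{(X-\alpha)^{j-1}(Y-\beta)^{k-1}}{(j-1)!\,(k-1)!}.
\end{equation*}
By \eqref{eq:full}, on conjugates of $(x,y)$ it is a function of $\alpha$, plus a function of $\beta$, plus a moderate error. Therefore the sums $\sum_l(T(\alpha_l,\beta_l)-T(\alpha_l,\beta_{l-1}))$ for $\gamma'$ and $\gamma''$ differ by a moderate polynomial. Comparing coefficients, we find that
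\begin{equation}\label{eq:moment}
\int_{\beta_0}^{\beta_n}\int_{\gamma'(\beta)}^{\gamma''(\beta)}\Pi(\alpha,\beta)\mu(\alpha,\beta)\,d\alpha\,d\beta
\end{equation}
is moderate for every polynomial $\Pi$ of degree less than $2n$ with bounded coefficients.

Cut $(\beta_0,\beta_n)$ at no more than $2n-2$ jump points $b_l$ of $\gamma'$ or $\gamma''$, so that $\gamma''-\gamma'$ is alternately nonnegative and nonpositive. Both staircases increase. So for each $l$ there is an $a_l$ such that both are at most $a_l$ before $b_l$ and at least $a_l$ after it. Take
\begin{equation*}
\Pi=\pm\prod_l(\alpha+\beta-a_l-b_l).
\end{equation*}
Between the staircases, $\Pi$ has the sign of $\gamma''-\gamma'$ and $|\Pi|\ge\prod_l|\beta-b_l|$. Thus there is no cancellation in \eqref{eq:moment}.

The region of integration contains a conjugate of $\Omega_p\times[y_{4/3},y_{5/3}]$, namely the one on the $i$th step of $\gamma$. There $v(\Pi)=0$, because each $b_l$ is within $\delta^\zeta$ of a jump of $\gamma$. Hence $\rho(p)>-\infty$, contradicting $p<p_1$.
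\end{proof}

\subsection{The Newton Polygon and Polynomial Approximations}

We return to the notation of Section \ref{sec:one}, with $J\ge2$. For $p>p_1$ put
\begin{equation*}
W_c(p)=e_c+cp\quad(0\le c<J-1),\qquad W_{J-1}(p)=\min\{e_{J-1},\rho(p)\}+(J-1)p.
\end{equation*}
Let $W=\min_cW_c$, and let $m(p)$ be the least index attaining the minimum. The function $W$ is finite and nondecreasing, and $W(p)\le e_c+cp$ for all $c\le J$. The index $m(p)$ is nonincreasing. By Corollary \ref{cor:step} it vanishes for $p>P(t)$. On an interval where $m(p)=m$, the function $W(p)-mp$ is nondecreasing, and it is constant if $m<J-1$.

For a function $\varphi(X)$, put
\begin{equation*}
v_p(\varphi)=\min_{c<J}\Big\{v\big(\sup_{\Omega_p}|\varphi^{(c)}|\big)+cp\Big\}.
\end{equation*}
This is nondecreasing in $p$. For a polynomial of degree less than $J$, it is the least valuation of a coefficient in the variable $(X-[x]_p)/\delta^p$. Let $\mathcal T_p\varphi$ be the Taylor polynomial of degree $J-1$ at $[x]_p$.

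\begin{lemma}\label{lem:label}
Let $p>p_1$ and $\Delta>0$. There is a polynomial $K_p(X,Y)$ over $\dcl(x)$, of bidegree at most $(J-1,k-1)$, such that
\begin{equation}\label{eq:label}
v_p(\mathcal T_pw_i-\pi_iK_p)\ge W(p)-\Delta\qquad\text{for all }i,
\end{equation}
and such that for every finite $F\subset\dcl(x)$ containing $[x]_p$,
\begin{equation}\label{eq:linear}
\D(K_p\mid F,y)\le(1-r/k)\D(K_p\mid F).
\end{equation}
\end{lemma}

\begin{proof}
We have
\begin{equation*}
\mathcal T_pw_1=\sum_{c<J}w_1^{(c)}(x)\frac{(X-x)^c}{c!}+\int_x^{[x]_p}\frac{(X-\xi)^{J-1}}{(J-1)!}\,\pi_1\partial_1^ju(\xi,\cdot)\,d\xi.
\end{equation*}
Replace each $w_1^{(c)}(x)$ by some $\pi_1H$, with $H$ over $\dcl(x)$ and an error of valuation at least $W(p)-cp-\Delta$. By (C) there is a $y^*>y$ in $\dcl(x)$ with $\mu(\Omega_p\times[y,y^*])\le\delta^{\rho(p)-\Delta}$. Replace $\partial_1^ju(\xi,\cdot)$ by its Taylor polynomial of degree $k-1$ at $y^*$. This produces a polynomial satisfying \eqref{eq:label} for $i=1$, and hence for all $i$. Define $K_p$ by rounding its coefficients, in the variables $(X-[x]_p)/\delta^p$ and $Y$, to precision $W(p)-\Delta$.

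The same construction applies to the triple $(a,k-1,\tilde\sigma)$ given by \eqref{eq:full}, and yields a polynomial $\tilde K_p$. For that triple $\pi_1$ is invertible on polynomials of degree less than $k$. So $[x]_p$ and $y$ determine $\tilde K_p$ to some finite precision. The first component of $w_i$ is the same for both triples, since $G_0=0$. Thus $K_p-\tilde K_p$ is moderate at $Y=y_1,\dots,y_k$, and so is moderate.

It follows that $[x]_p$ and $y$ determine $[K_p]_\tau$ for some real $\tau$. By \eqref{eq:label} they also determine $\pi_1K_p$ to precision $W(p)-\Delta$. Lemma \ref{lem:proj}, with $z=y$ and parameters $(F,[K_p]_\tau)$, now gives \eqref{eq:linear}.
\end{proof}

\subsection{Recovering the Digits of $x$}

Inequality \eqref{eq:linear} has the desired ratio $r/k$, but it assumes that $[x]_p$ is known. We now show that when $m(p)$ is large, the polynomials $K_p$ nearly determine the next digits of $x$.

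\begin{proof}[Proof of Theorem \ref{thm:run}]
Let $P^*=\inf\{p>p_1:m(p)<M\}$, so that $p_1\le P^*\le P(t)$. For $p>P^*$ the index $m=m(p)$ is less than $M\le J-1$. By Corollary \ref{cor:step},
\begin{equation*}
e_c+cp\ge W(p)=e_m+mp\ge\sigma-M(P(t)-P^*).
\end{equation*}
Letting $p\to P^*$ and using \eqref{eq:attain} proves (i).

For (ii), choose $D$ small depending on $\zeta$, and then $\Delta$ much smaller and dividing $D$. The \emph{grid} consists of the points $p_1+\zeta+l\Delta\le P^*$ with $l=0,1,\dots$. For $p$ in the grid put
\begin{equation*}
F_p=F\cup\{[x]_q,K_q: q\le p\text{ in the grid}\}.
\end{equation*}
Let $F'$ consist of $F$, all the $F_p$, and $[x]_{P^*}$. Put $\bar y_i=[y_i]_\zeta$ and $\bar y=(\bar y_1,\dots,\bar y_t)$. By (D1) and \eqref{eq:linear},
\begin{equation}\label{eq:chain}
\D(F'\mid F,y)\le\Big(1-\frac rk\Big)\D(F'\mid F)+\sum_p\D([x]_{p+\Delta}\mid F_p,y,\bar y)+(t+1)\zeta+\Delta.
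\end{equation}
Here we used that conditioning on $\bar y$ lowers the whole sum by at most $\D(\bar y)\le t\zeta$.

Divide the grid into blocks $[s,s+D)$, and put $q=s-3D$. Call a block \emph{good} if
\begin{itemize}
\item $[q,s+2D]\subset[p_1+\zeta,P^*)$,
\item $m(\cdot)$ is constant on $[q,s+2D]$, and
\item $W(s+2D)-W(q)\le\zeta$.
\end{itemize}
The number of other blocks is bounded independently of $D$, and each contributes at most $D$ to the sum. For small $D$ they contribute at most $\zeta$ in all. We will show that a good block contributes at most
\begin{equation}\label{eq:block}
\frac{4t}Mh+O(\sqrt\Delta),\qquad\text{where }h=\D(F_{s+D}\mid F_q).
\end{equation}
The numbers $h$ add up to at most $4\D(F'\mid F)$. So \eqref{eq:chain} and \eqref{eq:block} give (ii), after renaming $\zeta$.

\medskip
\textbf{Step 1: Local polynomials.} Fix a good block, and let $m\ge M$ be the value of $m(\cdot)$ there. Let $s^*\ge s$ be the supremum of the $p$ such that $F_q,[x]_s,y$ determine $[x]_p$. The terms with $p+\Delta\le s^*$ vanish, so we may assume $s^*<s+D$. Put
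\begin{equation*}
F^\circ=F_q\cup\{[x]_s,[x]_{s^*}\}.
\end{equation*}
For grid points $p\in(s^*,s+D)$, write
\begin{equation*}
\ell=p-s^*,\qquad\tau(p)=W(p)-\Delta-(m-2)\ell.
\end{equation*}
Then $\tau$ is increasing, and with $\omega=W(q)-\Delta$ we have
\begin{equation}\label{eq:range}
\omega\le\tau(p)\le\omega+\zeta.
\end{equation}

Taylor's formula in each variable gives
\begin{equation}\label{eq:split}
w_i=\pi_i(K_q+\Theta)+g_i+\pi_iR,\qquad g_i=\mathcal T_qw_i-\pi_iK_q,
\end{equation}
where
\begin{equation*}
R(X,Y)=\int_{[x]_q}^X\int_{\bar y_1}^Y\frac{(X-\xi)^{J-1}(Y-\eta)^{k-1}}{(J-1)!\,(k-1)!}\mu(\xi,\eta)\,d\eta\,d\xi
\end{equation*}
and $\Theta(X,Y)$ is a polynomial in $Y$ of degree less than $k$. Both $\Theta$ and $R$ are definable from $[x]_q$ and $\bar y_1$. Let $\bar\pi_i$ be the jet map at $\bar y_i$. By \eqref{eq:label}, the definition of $\rho$, and the assumption $r<k$,
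\begin{equation}\label{eq:sizes}
v_q(g_i)\ge\omega,\qquad v_q(\pi_iR)\ge\omega,\qquad v_q(\pi_iR-\bar\pi_iR)\ge\omega+\zeta.
\end{equation}

Let $\gamma_i(S)$ be the part of degree at most $m$ of $g_i([x]_{s^*}+\delta^{s^*}S)$. It is definable from $F^\circ$ and $y_i$, and $v(\gamma_i)\ge\omega$. Terms are discarded only if $m<J-1$. In that case $W$ is affine with slope $m$ on $[q,s+2D]$, and each discarded coefficient has valuation at least
\begin{equation}\label{eq:trunc}
\omega+(m+1)(s^*-q)\ge W(s^*)-\Delta+3D\ge\tau(p).
\end{equation}

\medskip
\textbf{Step 2: $F_p$ nearly determines $\gamma_i$ to precision $\tau(p)$.} Put $z=([x]_p-[x]_{s^*})/\delta^{s^*}$. For $c\le m-2$ let
\begin{equation*}
\Xi_c(Y)=\delta^{cs^*}\partial_X^c(K_p-K_q-\Theta)([x]_p,Y).
\end{equation*}
By \eqref{eq:label} and \eqref{eq:split}, for all $i$,
\begin{equation*}
v\Big(\delta^{cs^*}(g_i+\pi_iR)^{(c)}([x]_p)-\pi_i\Xi_c\Big)\ge W(p)-\Delta-c\ell\ge\tau(p).
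\end{equation*}
Taking $i=1,\dots,k$ and interpolating shows that $v(\Xi_c)\ge\omega$. By \eqref{eq:range} and \eqref{eq:sizes}, the lower bound $\tau(p)$ therefore remains valid for $i=1$ with $\bar\pi_1$ in place of $\pi_1$. Together with \eqref{eq:trunc}, this shows that $F_p$ and $\bar y_1$ determine $\gamma_1(z),\dots,\gamma_1^{(m-2)}(z)$ to precision $\tau(p)$.

By the choice of $s^*$, the point $z$ is spread over $(F^\circ,y_1)$. Also, $F_p$ determines $z$ and $F^\circ$. We apply Lemma \ref{lem:proj} to $\gamma_1$, with $m-1$ derivatives out of $m+1$. For $\omega\le\tau'\le\tau(p)$ it gives
\begin{equation}\label{eq:extra}
\D\big([\gamma_1]_{\tau(p)}\mid F_p,\bar y_1,[\gamma_1]_{\tau'}\big)\le\frac2m\,\D\big([\gamma_1]_{\tau(p)}\mid F^\circ,\bar y_1,[\gamma_1]_{\tau'}\big).
\end{equation}
By indiscernibility the same holds for each $(\gamma_i,\bar y_i)$.

Let $\Gamma=\D([\gamma_1]_{\tau(p)}\mid F^\circ,\bar y_1)$ for the last $p$ in the block. Since $[\gamma_1]_\omega$ has dimension zero, \eqref{eq:extra} with $\tau'=\omega$ gives $\Gamma\le h+2\Gamma/m$. Thus $\Gamma\le2h$.

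Put $Z_p=([\gamma_i]_{\tau(p)})_{i=1}^t$ for $p>s^*$, and let $Z_p$ be empty for $p\le s^*$. Apply \eqref{eq:extra} at consecutive grid points and telescope the right sides. We obtain
\begin{equation}\label{eq:total}
\sum_{s^*<p<s+D}\D(Z_p\mid F_p,\bar y,Z_{p-\Delta})\le\frac{2t}m\Gamma\le\frac{4t}Mh.
\end{equation}

\medskip
\textbf{Step 3: $Z_p$ determines the next digits.} Call $p$ \emph{regular} if $\ell\ge\sqrt\Delta$ and $W(p+\Delta)-W(p)<\sqrt\Delta$. There are $O(\Delta^{-1/2})$ other points in the block with $p+\Delta>s^*$, and each contributes at most $\Delta$. We claim that for regular $p$, the data $F^\circ,\bar y,Z_p$ determine $[x]_{p+\Delta}$.

By \eqref{eq:split}, $f_\lambda$ is the divided difference of the data $g_i+\pi_iR$. Let $\bar f_\lambda$ be the corresponding divided difference, with nodes $\bar y_i$, of the data
\begin{equation*}
[\gamma_i]_{\tau(p)}\Big(\frac{X-[x]_{s^*}}{\delta^{s^*}}\Big)+\bar\pi_iR.
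\end{equation*}
It is definable from $F^\circ,\bar y,Z_p$. Since $m<J$, we have $\bar f_\lambda^{(J)}>0$ as in \eqref{eq:spline}. Moving the nodes changes the coefficients by terms of valuation at least $\zeta$. So \eqref{eq:range}, \eqref{eq:sizes} and \eqref{eq:trunc} give
\begin{equation*}
v_{s^*}(f_\lambda-\bar f_\lambda)\ge\tau(p).
\end{equation*}

Let $c=m-1$. As $p+\ell\le s+2D$, we have
\begin{equation*}
e_c+c(s^*+2\ell)\ge W(p+\ell)\ge W(p)+m\ell,
\end{equation*}
and so $e_c\ge\tau(p)-cs^*$. By Lemma \ref{lem:basic}(i), $v(\bar f_\lambda^{(c)}(x))\ge\tau(p)-cs^*$.

Suppose the claim fails. Lemma \ref{lem:basic}(iii) then extends this bound to all of $2\Omega_{p+\Delta}$, for $\bar f_\lambda^{(c)}$ and hence for $f_\lambda^{(c)}$. By Lemma \ref{lem:basic}(ii),
\begin{equation*}
W(p+\Delta)=W_m(p+\Delta)\ge\tau(p)+(m-1)(\ell+\Delta)\ge W(p)+\ell.
\end{equation*}
This contradicts regularity and proves the claim.

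\medskip
\textbf{Step 4: Summation.} By (D1),
\begin{equation*}
\D(Z_p\mid F_p,\bar y)=\D(Z_{p-\Delta}\mid F_p,\bar y)+\D(Z_p\mid F_p,\bar y,Z_{p-\Delta}).
\end{equation*}
The difference $\D(Z_p\mid F_p,\bar y)-\D(Z_p\mid F_{p+\Delta},\bar y)$ is always nonnegative. For regular $p$ it is at least $\D([x]_{p+\Delta}\mid F_p,\bar y)$, by Step 3. The sum of these differences telescopes to at most the left side of \eqref{eq:total}. This proves \eqref{eq:block}, and with it the theorem.
\end{proof}

\section{Optimization over Paths and Proof of Main Theorem}\label{sec:opt}

We say that a move between attainable triples \emph{costs} $\kappa$ if it lowers the precision by at most $\kappa$ plus an arbitrarily small amount. A move is \emph{horizontal} if it raises the first index and \emph{vertical} if it raises the second. If a sequence of moves leads from $(0,0,e)$ to the line $b=k$, then $e$ is at most the total cost.

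\begin{lemma}\label{lem:path}
Let $1\le a\le j$ and $1\le b\le k$. There is a path of unit moves from $(0,0)$ to $(a-1,b-1)$, which may be prolonged to $(a-1,b)$, with the following property. For every finite $F\subset\dcl(x)$, its $n_1$ horizontal moves cost in total at most
\begin{equation*}
n_1(A+\D(F))+\Big(\frac{ka}b+2a\Big)\MI(x;y\mid F).
\end{equation*}
The symmetric bound holds for its vertical moves.
\end{lemma}

\begin{proof}
Until the path reaches $(a-1,b-1)$, move horizontally from $(c,d)$ if $(c+1)b\le(d+1)a$, and vertically otherwise. Every vertical move, including the optional last one, then satisfies the symmetric inequality.

By Corollary \ref{cor:step}, a horizontal move from $(c,d)$ costs $P(t_d)$, where $t_d=\lceil k/(d+1)\rceil+1$. Given $s$, consider the last such move with $t_d\ge s$. It satisfies
\begin{equation*}
(c+1)s\le\frac{(d+1)a}b\Big(\frac k{d+1}+2\Big)\le\frac{ka}b+2a.
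\end{equation*}
So at most $(ka/b+2a)/s$ moves have $t_d\ge s$. By \eqref{eq:crude},
\begin{equation*}
P(t_d)\le A+\D(F)+\D([x]_{P(t_d)}\mid F).
\end{equation*}
Summation by parts and Lemma \ref{lem:amort} finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:goal}]
Assume $j\ge k$, and put $a=\lceil\sqrt{jk}\,\rceil\le j$.

\textbf{Case 1:} Suppose $j\ge81k$, or $j+k$ is below a fixed absolute constant. Lemma \ref{lem:path}, with $b=k$ and $F$ empty, gives
\begin{equation*}
e\le jA+kB+\Big(3a+\frac{jk}a+2k\Big)I\le jA+kB+9\sqrt{jk}\,I.
\end{equation*}
In this case $9\sqrt{jk}\le\Lambda$, provided $C$ is large.

\textbf{Case 2:} Suppose $k\le j<81k$ and $k$ is large. Implicit constants are now absolute. Put
\begin{equation*}
Q=\lfloor k^{1/7}\rfloor,\qquad M=Q^3,\qquad a_l=\lfloor la/Q^2\rfloor,\qquad b_l=\lfloor lk/Q^2\rfloor.
\end{equation*}
First go to $(a_Q,b_Q)$ by Lemma \ref{lem:path}. Then, for $l=Q,Q+1,\dots$, use Theorem \ref{thm:run} to make the long moves
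\begin{equation*}
(a_l,b_l)\longrightarrow(a_l,b_{l+1})\longrightarrow(a_{l+1},b_{l+1}),
\end{equation*}
stopping when the second index reaches $b_{Q^2}=k$. Each has length at least $Q^5-1>M$. We have $r<k$ for the horizontal moves, $r<j$ for the vertical moves, and $t=O(Q)$ for both.

Consider the horizontal move of index $l$, where $Q\le l\le Q^2-2$, and let $P_l^*$ be its value of $P^*$. By \eqref{eq:depth} and \eqref{eq:crude}, it costs at most
\begin{equation}\label{eq:cost}
(a_{l+1}-a_l)\big(A+\D([x]_{P_l^*})\big)+O(Q^4)I.
\end{equation}
Start from $F^{Q^2-1}=\{[x]_{p_1}\}$. In decreasing order of $l$, let $F^l\supset F^{l+1}$ be given by Theorem \ref{thm:run}(ii). Then $\D([x]_{P_l^*})\le\D(F^l)$. The nonnegative numbers
\begin{equation*}
\iota^+=\MI([x]_{p_1};y),\qquad\iota_l=\MI(F^l;y\mid F^{l+1}),\qquad\iota^-=\MI(x;y\mid F^Q)
\end{equation*}
add up to $I$.

For the move of index $l$ we have $r/k\ge(l+1)/Q^2\ge1/Q$ and $16t/M=O(Q^{-2})$. Up to an arbitrarily small error,
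\begin{equation*}
\D(F^l\mid F^{l+1})\le\big(1+O(1/Q)\big)\frac{Q^2}{l+1}\,\iota_l.
\end{equation*}
Add up \eqref{eq:cost} and the bound of Lemma \ref{lem:path} with $F=F^Q$. The contributions are as follows.
\begin{itemize}
\item The term $\D(F^l\mid F^{l+1})$ has coefficient $a_{l+1}\le(l+1)a/Q^2$. It contributes at most $(1+O(1/Q))a\iota_l$.
\item The term $\D([x]_{p_1})$ has coefficient at most $a$. By Lemma \ref{lem:stair} it contributes at most $a\iota^++O(I)$.
\item The coefficient of $\iota^-$ is $k(a_Q+1)/(b_Q+1)+2(a_Q+1)\le(1+O(1/Q))a$.
\item The coefficient of $A$ is at most $a$, and the errors in \eqref{eq:cost} total $O(Q^6)I$.
\end{itemize}
Thus the horizontal moves cost at most $jA+(a+O(k^{6/7}))I$.

The vertical moves are treated in the same way. The move of index $l$ has $r/j\ge la/(Q^2j)\ge1/(9Q)$, and the corresponding coefficient is $b_{l+1}\le(l+1)k/Q^2$. Their quotient is at most $(1+1/Q)jk/a$. The coefficient of $\D([y]_{q_1})$, where $q_1$ is the counterpart of $p_1$, is at most $k\le jk/a$. The unit moves give the coefficient $(1+O(1/Q))jk/a$. So the vertical moves cost at most $kB+(jk/a+O(k^{6/7}))I$.

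Since $a+jk/a\le2\sqrt{jk}+1$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bound was shown in Section \ref{sec:back}. Suppose \eqref{eq:est} fails for some $N$. By Proposition \ref{prop:goal} and \eqref{eq:budget},
\begin{equation*}
N=jp_0+kq_0+e\le j(p_0+A)+k(q_0+B)+\Lambda I\le(j+k)(1-I)+\Lambda I\le\Lambda.
\end{equation*}
Hence \eqref{eq:est} holds for every $N>\Lambda$.
\end{proof}

\end{document}
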